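\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gh}{\mathfrak h}
\newcommand{\gS}{\mathfrak S}
\newcommand{\im}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\Id}{\mathds 1}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\title[Ergodicity and thermalization in a generic trap]{Ergodicity of non-linear Gibbs measures and thermalization of generic trapped Bose gases}
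\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the renormalized Hartree equation on $\R^d$, $d\leq 3$, with a smooth confining potential and a smooth pair interaction of positive type. For a Baire-generic choice of these two functions we prove that the Gibbs measure conditioned on the mass is weakly mixing, hence ergodic, for every mass and every positive coupling constant. No noise or damping is added. For the same potentials we deduce quantum ergodicity of the $N$-boson Hamiltonian in the classical field limit: almost all eigenfunctions in the canonical ensemble have the reduced density matrices of the Gibbs measure. States dominated by the canonical ensemble thermalize, on a time scale independent of $N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A trapped gas of many weakly interacting bosons, at a suitably large temperature $T$, is described by a random classical field $u$. This field evolves according to the Hartree equation
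\begin{equation}\label{eq:Hartree}
\im\partial_t u=\left(-\Delta+V+g\,w*\wick{|u|^2}\right)u,
\end{equation}
where the colons indicate that a Gaussian mean has been subtracted. At fixed particle number, its equilibrium law is formally
\begin{equation}\label{eq:formal}
d\mu_{g,m}(u)\propto \exp\left(-\langle u,(-\Delta+V)u\rangle-\frac g2\int \wick{|u|^2}\,\big(w*\wick{|u|^2}\big)\right)\delta\left(\int\wick{|u|^2}-m\right)du .
\end{equation}
How much is known about this description depends on the time scale.

\medskip

\noindent\textbf{Equilibrium.} Grand-canonical Gibbs states converge to non-linear Gibbs measures. See~\cite{LNR15} for one dimension, \cite{LNR21,FKSS22} for two and three dimensions, \cite{FKSS25,NZZ25} for local interactions and~\cite{Lu} for attractive ones. Dinh and Rougerie~\cite{DR} derived the conditioned measure from the canonical ensemble, in one-dimensional traps where the mass is finite. Their paper is our starting point.

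\medskip

\noindent\textbf{Bounded times.} Flows preserving Gibbs measures were constructed in~\cite{Bo94,Bo97,DNY}, among many other works. Time-dependent quantum correlations converge to classical ones, by~\cite{FKSS19} in one dimension and by the recent work of Nam, Zhu and Zhu~\cite{NZZ26} on the two- and three-dimensional tori.

\medskip

\noindent\textbf{Long times.} The measure~\eqref{eq:formal} gives the long-time statistics of an isolated field only if no conserved quantity is left once the mass is fixed. This question of ergodicity goes back to Lebowitz, Rose and Speer~\cite{LRS} and to Bourgain. It motivated the construction of conditioned measures by Oh and Quastel~\cite{OQ}, and it has remained open, see e.g. the introduction of~\cite{ARS}. Approach to equilibrium is known when noise is added~\cite{LMW,CFL}.

The quantum counterpart is the eigenstate thermalization hypothesis~\cite{De,Sr}, according to which individual eigenfunctions are already thermal. For spatial averages in translation-invariant systems, integrable or not, a weak form of it follows from the law of large numbers~\cite{BKL}. That argument does not apply here, because the observables keep fluctuations of order one under~\eqref{eq:formal}.

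\bigskip

We answer both questions for generic $V$ and $w$, in dimensions $d=1,2,3$. We show that~\eqref{eq:Hartree} is weakly mixing for $\mu_{g,m}$, for all $m$ and all $g>0$. We then show that almost every eigenfunction $\Psi$ of the $N$-body Hamiltonian satisfies
$$ \frac{r!}{T^r}\,\big(|\Psi\rangle\langle\Psi|\big)^{(r)}\simeq\int|u^{\otimes r}\rangle\langle u^{\otimes r}|\,d\mu_{g,m}(u).$$
The operator $-\Delta+V$ has discrete spectrum, so both statements are false at $g=0$. They are effects of the interaction, however weak. By contrast, a generic smooth Hamiltonian system with finitely many degrees of freedom is not ergodic~\cite{MM}. Three difficulties have to be overcome.

\medskip

\noindent$\bullet$ Only two functions on $\R^d$ may be perturbed. The equation stays cubic, and one cannot modify it locally in phase space.

\medskip

\noindent$\bullet$ The mass is infinite in general, and no Cauchy theory is available for the traps we consider.

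\medskip

\noindent$\bullet$ The quantum estimates must hold at fixed $N$ and uniformly in time.

\section{Main results}

Let $d\leq3$ and $\gh=L^2(\R^d)$. The norm of the Schatten class $\gS^p$ is denoted by $\|\cdot\|_p$.

\begin{assumption}[\textbf{Traps and interactions}]\mbox{}\\
The set $\cV$ consists of all $V\in C^\infty(\R^d)$ such that $V\geq1$, $V(x)\to\infty$ as $|x|\to\infty$, and
$$ h:=-\Delta+V\quad\text{satisfies}\quad h^{-1}\in\gS^2 .$$
We say that $V_n\to V$ if $V_n\to V$ in $C^\infty_{\rm loc}$, $1/V_n\to1/V$ uniformly and $h_n^{-1}\to h^{-1}$ in $\gS^2$.

The set $\cW$ consists of all $w(x)=\int e^{\im k\cdot x}\,\widehat w(k)dk$, with $\widehat w\geq0$ even, such that the norms $\int(1+|k|)^j|\widehat w(k)|dk$, $j\geq 0$, are finite. These norms define its topology.
\end{assumption}

Both spaces are completely metrizable. For $\cV$, note that local convergence of potentials implies strong resolvent convergence, which identifies the limit of $h_n^{-1}$. The conditions $h^{-1}\in\gS^2$ and $0\leq\widehat w\in L^1$ are the usual ones for Wick renormalization, cf.~\cite{LNR21}. For example, $(1+|x|^2)^{s/2}\in\cV$ if $s>2d/(4-d)$.

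With the real functions $\phi_k(x)=\cos(k\cdot x)+\sin(k\cdot x)$ we have
$$ g\,w(x-y)=\int\phi_k(x)\phi_k(y)\,d\nu(k),\qquad \nu:=g\,\widehat w(k)dk .$$

\subsection{Classical and quantum models}
Write $h=\sum_j\lambda_j|u_j\rangle\langle u_j|$ with increasing eigenvalues, and let $P_n$ project on $u_1,\dots,u_n$. A field $u=\sum\alpha_ju_j$ is identified with $(\alpha_j)\in\C^\N$.

\begin{definition}[\textbf{Gaussian measure and Wick ordering}]\mbox{}\\
Let $d\mu_0=\prod_j\pi^{-1}\lambda_je^{-\lambda_j|\alpha_j|^2}d\alpha_j$. For a bounded operator $A$ set
$$ \xi(A):=\lim_{n\to\infty}\Big(\langle u,P_nAP_nu\rangle-\Tr[P_nAP_nh^{-1}]\Big)\quad\text{in }L^2(\mu_0).$$
The renormalized mass is $M:=\xi(\Id)$. For $A=\Id$ the limit also exists almost surely.
\end{definition}

\begin{definition}[\textbf{Gibbs measure at fixed mass}]\label{def:mass}\mbox{}\\
For $m\in\R$ let $\rho=m-M(u)+|\alpha_1|^2$, which does not depend on $\alpha_1$. Let $u^m$ be obtained from $u$ by changing the modulus of $\alpha_1$ to $\sqrt{\rho_+}$. Define
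\begin{equation}\label{eq:cond}
\int G\,d\widetilde\mu_m:=\int G(u^m)\,\lambda_1e^{-\lambda_1\rho}\,\Id_{\rho>0}\,d\mu_0(u).
\end{equation}
This measure is non-zero exactly when $m>-\Tr h^{-1}$. For such $m$, let $\mu_{g,m}$ be the probability measure proportional to
$$ e^{-D}\widetilde\mu_m,\qquad D:=\frac12\int\xi(\phi_k)^2\,d\nu(k).$$
\end{definition}

The measure $\widetilde\mu_m$ lives on $\{M=m\}$, depends continuously on $m$, and satisfies $\int\widetilde\mu_m\,dm=\mu_0$. It is therefore the conditioning of~\cite{OQ,DR}, up to normalization and to a shift of the mass. The variables $\xi(A)$ and $\langle f,u\rangle$, $f\in\gh$, are well defined for it, see~\eqref{eq:moments}.

We read~\eqref{eq:Hartree} as the system
$$ \im\dot\alpha_j=\lambda_j\alpha_j+\int\xi(\phi_k)\langle\phi_ku_j,u\rangle\,d\nu(k),\qquad j\geq1 .$$
A \emph{dominated solution} is a random curve which almost surely solves this system, and whose law at each time is at most $C\mu_{g,m}$ for a fixed $C$. We say that there is a \emph{unique flow} if there is a group $(\Phi_t)_{t\in\R}$ of measure-preserving maps, almost all of whose orbits are solutions, such that every dominated solution is almost surely equal to $\Phi_t(u(0))$.

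On the quantum side, let $\gamma_T=(e^{h/T}-1)^{-1}$ and $\varrho_T(x)=\gamma_T(x,x)$. The Hamiltonian on $\gh^N=L^2_{\rm sym}(\R^{dN})$, with the counter-term corresponding to Wick ordering, is
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N\Big(h-\frac gT\,w*\varrho_T\Big)_{x_j}+\frac gT\sum_{i<j}w(x_i-x_j).
\end{equation}
The canonical state is $\Gamma^c=Z^{-1}e^{-H_N/T}$. The reduced density matrices of a state $\Xi$ are $\Xi^{(r)}=\binom Nr\Tr_{r+1\to N}\Xi$. We consider the regime
\begin{equation}\label{eq:regime}
T\to\infty,\qquad N=\Tr\gamma_T+mT+o(T).
\end{equation}

\subsection{Ergodicity and thermalization}

\begin{theorem}[\textbf{Generic weak mixing}]\label{thm:classical}\mbox{}\\
There is a dense $G_\delta$ set $\cG\subset\cV\times\cW$ with the following property. For all $(V,w)\in\cG$, all $g>0$ and all $m>-\Tr h^{-1}$, Equation~\eqref{eq:Hartree} has a unique flow preserving $\mu=\mu_{g,m}$, and for all $F,G\in L^2(\mu)$
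\begin{equation}\label{eq:mixing}
\frac1\tau\int_0^\tau\left|\int F\,(G\circ\Phi_t)\,d\mu-\int Fd\mu\int Gd\mu\right|dt\xrightarrow[\tau\to\infty]{}0 .
\end{equation}
In particular, $\tau^{-1}\int_0^\tau G(\Phi_tu)dt\to\int Gd\mu$ for $\mu$-almost every $u$.
\end{theorem}

\begin{theorem}[\textbf{Thermalization of the Bose gas}]\label{thm:quantum}\mbox{}\\
Let $(V,w)\in\cG$, $g>0$ and $m>-\Tr h^{-1}$. Fix $r\geq1$ and $A\in\gS^2(\gh^r)$, and for an $N$-particle state $\Xi$ set
$$ \mathrm{Err}(\Xi):=\left|\Tr\left[A\left(\frac{r!}{T^r}\,\Xi^{(r)}-\int|u^{\otimes r}\rangle\langle u^{\otimes r}|\,d\mu_{g,m}(u)\right)\right]\right| .$$
In the regime~\eqref{eq:regime} the following holds.
\begin{enumerate}
\item For any choice of orthonormal bases of eigenfunctions, $H_N\Psi_j=\mathcal E_j\Psi_j$,
$$ \frac1Z\sum_je^{-\mathcal E_j/T}\,\mathrm{Err}\big(|\Psi_j\rangle\langle\Psi_j|\big)\longrightarrow0 .$$
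\item For any states $\Xi_T\leq C\,\Gamma^c$, with $C$ fixed, and any times $\tau_T\to\infty$,
$$ \frac1{\tau_T}\int_0^{\tau_T}\mathrm{Err}\big(e^{-\im tH_N}\,\Xi_T\,e^{\im tH_N}\big)\,dt\longrightarrow0 .$$
\end{enumerate}
\end{theorem}

The limit theorems quoted in the introduction determine the average of the density matrices over all eigenfunctions. Item (1) determines them for almost every single eigenfunction, in the manner of the quantum ergodicity theorem~\cite{Sh,Ze,CdV}. In Item (2), $\tau_T$ may grow arbitrarily slowly or arbitrarily fast. Thus the gas relaxes on a time scale independent of $N$, and it is in equilibrium at most later times.

\subsection{Proof strategy}
We show that, generically, every bounded eigenfunction of the Liouville operator is constant. In Section~\ref{sec:conserved} we quantify the failure of this property by upper semi-continuous functions of $(V,w)$, defined without any flow. By Baire's theorem it is then enough to make each of them small by a small perturbation. This scheme follows~\cite{OU,KMS}.

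The main idea is to hide a heat bath in the trap. We enclose the center of the trap in a large box, and place far away a long and fine Kronig--Penney lattice. Its modes have high energy, so it changes $h^{-1}$ little in $\gS^2$. Its particles are heavy but have velocities of order one, so its density fluctuations behave like harmonic oscillators with a continuum of frequencies. A small oscillating tail added to $w$ couples them to the box. In Section~\ref{sec:bath} we obtain in this way a reservoir of Ford--Kac--Mazur type~\cite{FKM}. The reservoir exists only in a limit used in the proof: the traps in $\cG$ have compact resolvent.

In Section~\ref{sec:ergodic} we prove that the mass is the only conserved quantity of the box coupled to this reservoir. Incoming and outgoing waves, in the spirit of Jak\v si\'c and Pillet~\cite{JP}, show that an eigenfunction does not depend on the bath. It is then an eigenfunction for every external potential at once. This allows us to remove the non-linearity and to conclude by a computation for the Laplacian.

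In Section~\ref{sec:quantum} we pass to the quantum problem. We use the random field representation of Fr\"ohlich, Knowles, Schlein and Sohinger~\cite{FKSS22}, with a Fourier transform in $N$. The dynamics is identified through dominated solutions of the Liouville equation, as in~\cite{NZZ26}.

\subsection{Possible extensions} Our results leave the following questions open.

\medskip

\noindent\textbf{Prescribed potentials.} We obtain no explicit element of $\cG$. Generic traps are irregular at infinity, and generic interactions tend to zero without a rate. In one dimension the traps with $\Tr h^{-1}<\infty$, which include those of~\cite{DR}, form a meagre subset of $\cV$, and we prove nothing about them. The problem of~\cite{LRS} for a given local non-linearity on the torus is not solved here either.

\medskip

\noindent\textbf{Rates and exceptional states.} The argument gives no rate in~\eqref{eq:mixing}. It does not exclude non-thermal eigenfunctions of vanishing total Gibbs weight.

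\section{Conserved quantities at fixed mass}\label{sec:conserved}

In this section $h>0$ is any self-adjoint operator on $L^2(O)$, $O\subset\R^d$ open, with $h^{-1}\in\gS^2$ and a simple lowest eigenvalue. We extend $h^{-1}$ by zero to $\gh$. We also allow $\widehat w$ to be any finite even positive measure.

\subsection{The Liouville operator}
Wick's theorem gives
$$ c(A,B):=\int\xi(A)\xi(B)\,d\mu_0=\Tr[h^{-1}Ah^{-1}B].$$
For $p<\infty$ and $\mu=\mu_0$, hypercontractivity yields
\begin{equation}\label{eq:moments}
\|\xi(A)\|_{L^p(\mu)}\leq C\|h^{-1/2}Ah^{-1/2}\|_2,\qquad\|\langle f,u\rangle\|_{L^p(\mu)}\leq C\|h^{-1/2}f\| .
\end{equation}
The same bounds hold for $\mu=\widetilde\mu_m$. Indeed $u^m=u+\delta u_1$, where $\delta$ has all moments, and
\begin{equation}\label{eq:shift}
\xi(A)(u^m)=\xi(A)(u)+\bar\delta\langle u_1,Au\rangle+\delta\langle u,Au_1\rangle+|\delta|^2\langle u_1,Au_1\rangle .
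\end{equation}
The law of $\rho$ has no atom. Hence~\eqref{eq:cond} and~\eqref{eq:shift} also show that the $\widetilde\mu_m$-integrals of the explicit functions below are continuous in $m$.

Our test functions are $E_f(u)=e^{2\im\,\mathrm{Re}\langle f,u\rangle}$, $f\in D(h)$. Set
$$ X_AE_f:=\big(\langle A^*f,u\rangle-\langle u,Af\rangle\big)E_f,\qquad L:=X_h+\int\xi(\phi_k)X_{\phi_k}\,d\nu(k),\qquad\dot A:=\im[h,A].$$
For self-adjoint $A$, $X_A$ is the derivative along $u\mapsto e^{-\im tA}u$. Thus $L$ is the derivative along~\eqref{eq:Hartree}.

\begin{definition}[\textbf{Weak eigenfunctions}]\mbox{}\\
A weak eigenfunction for a measure $\mu$, with eigenvalue $z\in\C$, is a function $F\in L^\infty(\mu)$ such that
\begin{equation}\label{eq:weak}
\int F\,(L-z)G\,d\mu=0\quad\text{for all test functions }G.
\end{equation}
\end{definition}

By Fourier superposition and a cut-off, \eqref{eq:weak} extends to $C^1$ functions $G$ of finitely many coordinates with polynomially bounded gradient.

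\begin{lemma}[\textbf{Invariance and quadratic observables}]\label{lem:generator}\mbox{}\\
Let $\mu=e^{-D}\widetilde\mu_m$. Then $F=1$ is a weak eigenfunction with $z=0$. Moreover, if $A=A^*$ and $\dot A$ are bounded, every weak eigenfunction satisfies~\eqref{eq:weak} with $G=E_fe^{\im\xi(A)}$, where
\begin{equation}\label{eq:Lxi}
L\xi(A)=\xi(\dot A)+\int\xi(\phi_k)\Big(\xi\big(\im[\phi_k,A]\big)+c(\dot A,\phi_k)\Big)d\nu(k).
\end{equation}
\end{lemma}

\begin{proof}
Replace $\phi_k$ by $P_n\phi_kP_n$ in $L$ and $D$. The resulting flow is a Hamiltonian ODE on the first $n$ modes, and it rotates the others. It preserves $M$ and its own Gibbs measure. Letting $n\to\infty$ gives $\int\vartheta(M)(LE_f)e^{-D}d\mu_0=0$ for bounded $\vartheta$. This is the first claim for almost every $m$, hence for all $m$ by continuity.

If $A=P_nAP_n$, then $L\xi(A)=\langle u,\dot Au\rangle+\int\xi(\phi_k)\langle u,\im[\phi_k,A]u\rangle d\nu$. This equals~\eqref{eq:Lxi}, because $\Tr[h^{-1}\dot A]=0$ and
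$$\Tr\big[h^{-1}\,\im[\phi_k,A]\big]=\Tr\big[\phi_k\,\im[A,h^{-1}]\big]=c(\dot A,\phi_k).$$
For general $A$, apply this to $P_nAP_n$ and pass to the limit using~\eqref{eq:moments}.
\end{proof}

\subsection{Functions of the mass}
For a finite rank operator $A$ such that $A$ and $A^*$ have range in $D(h)$, let
$$ K_{A,f}:=X_AE_f+\langle u,\dot Au\rangle E_f .$$

\begin{lemma}[\textbf{Invariance under rotations}]\label{lem:rot}\mbox{}\\
Let $\mu=\mu_0$ or $\mu=\widetilde\mu_m\neq0$, and let $F\in L^\infty(\mu)$. If $F$ is a function of $M$, then $\int FK_{A,f}\,d\mu=0$ for all $A$ and $f$. Conversely, suppose that this identity holds for all $f$ and all $A=|u_j\rangle\langle u_l|$, where $\{j,l\}$ runs over the edges of a connected graph on $\N$. Then $F$ is a function of $M$. For $\mu=\widetilde\mu_m$, this means that $F$ is constant.
\end{lemma}

\begin{proof}
Let $\mathcal F_n$ be generated by $\|P_nu\|$ and $(\alpha_j)_{j>n}$. For both measures, the law of $P_nu$ given $\mathcal F_n$ is proportional to $e^{-\langle u,hP_nu\rangle}$ times the uniform measure on a sphere. If $A=A^*=P_nAP_n$, then $K_{A,f}\,e^{-\langle u,hP_nu\rangle}$ is the derivative of $E_f\,e^{-\langle u,hP_nu\rangle}$ along the rotation $e^{-\im tA}$. The first claim follows for such $A$, and in general by linearity and approximation.

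For the converse, relabel the modes $j\geq2$ so that the graph is connected on each set $\{1,\dots,n\}$. The hypothesis extends to smooth compactly supported cylindrical test functions. It then says that $F$ is invariant under the rotations generated by the real and imaginary parts of $|u_j\rangle\langle u_l|$. Those with $j,l\leq n$ generate $SU(n)$, which is transitive on spheres. So $F$ is $\mathcal F_n$-measurable for all $n\geq2$.

Let $G$ be a bounded continuous function of $\alpha_1,\dots,\alpha_l$, and let $M_n=\xi(P_n)$. Let $q_n$ be the density of $M_n-M_l$ under $\mu_0$. Then
$$ \E_\mu[G\,|\,\mathcal F_n]=\frac{p^G_n(M_n)}{p^1_n(M_n)},\qquad p_n^G(x):=\int G\,q_n(x-M_l)\,d\mu_0 .$$
The Fourier transform of $q_n$ has modulus $\prod_{l<j\leq n}(1+s^2/\lambda_j^2)^{-1/2}$. As in~\cite{OQ,DR}, dominated convergence shows that $q_n$ converges uniformly to a continuous function. Hence $\E_\mu[G|\mathcal F_n]$ converges almost surely to a function of $M$, which must be $\E_\mu[G|M]$. We obtain $\int FG\,d\mu=\int F\,\E_\mu[G|M]\,d\mu$ for all such $G$, that is, $F=\E_\mu[F|M]$.
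\end{proof}

\subsection{Dependence on the potentials}
Fix $\psi,f\in C_c^\infty(\R^d)$ and $R\geq1$. When $\psi\in D(h)$, put $K=K_{|\psi\rangle\langle\psi|,f}$ and
\begin{equation}\label{eq:defect}
\mathcal D_{\psi,f,R}(h,\widehat w):=\sup\left|\int FK\,d\widetilde\mu_m\right| .
\end{equation}
The supremum is over $g\in[1/R,R]$, $|m|\leq R$, and all weak eigenfunctions $F$ for $e^{-D}\widetilde\mu_m$ with $|F|\leq1$ and $|z|\leq R$.

\begin{lemma}[\textbf{Upper semi-continuity}]\label{lem:usc}\mbox{}\\
Suppose that $h_n^{-1}\to h^{-1}$ in $\gS^2$, that $h_n\psi\to h\psi$, and that $\widehat w_n\to\widehat w$ narrowly. Then
$$\limsup_{n\to\infty}\mathcal D_{\psi,f,R}(h_n,\widehat w_n)\leq\mathcal D_{\psi,f,R}(h,\widehat w).$$
\end{lemma}

\begin{proof}
Take almost optimal $F_n$. Along a subsequence, $(g_n,m_n,z_n)\to(g,m,z)$. Realize all the Gaussian fields as $u^{(n)}=h_n^{-1/2}\zeta$, with a single white noise $\zeta$. Since $h_n^{-1/2}\to h^{-1/2}$ in $\gS^4$, the variables $\xi(A)$ and $\langle v,u\rangle$ converge in every $L^p$, uniformly for $\|A\|,\|v\|\leq1$. The maps $k\mapsto\xi(\phi_k)$ and $k\mapsto\langle\phi_kv,u\rangle$ are bounded and continuous into $L^p$, so the integrals against $\widehat w_n$ converge too. The lowest eigenvalue and eigenfunction of $h_n$ converge as well.

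Given $v\in D(h)$, let $v_n=h_n^{-1}hv$. Evaluate $e^{-D_n}(L_n-z_n)E_{v_n}$ and $K_n$ at $(u^{(n)})^{m_n}$, and multiply by the weight in~\eqref{eq:cond}. By~\eqref{eq:shift}, the results converge in $L^1$ to the corresponding quantities for $(h,\widehat w)$. Let $\widetilde F$ be a weak-$\star$ limit point of $F_n((u^{(n)})^{m_n})$, and define $F$ by
$$ \int FG\,d\widetilde\mu_m=\E\big[\widetilde F\,G(u^m)\,\lambda_1e^{-\lambda_1\rho}\Id_{\rho>0}\big].$$
Then $|F|\leq1$, $F$ is a weak eigenfunction, and $\int F_nK_n\,d\widetilde\mu^{(n)}_{m_n}\to\int FK\,d\widetilde\mu_m$ along the subsequence.
\end{proof}

\section{From a remote lattice to a heat bath}\label{sec:bath}

Fix $(V,w)\in\cV\times\cW$, the data $\psi,f,R$ of~\eqref{eq:defect}, and a small $\eps>0$. Let $\Omega$ be an open box containing the supports of $\psi$ and $f$. We choose its side lengths $\ell_i$ so that the numbers $\ell_i^{-2}$ are rationally independent. Let $h_\Omega$ be $-\Delta+V$ on $\Omega$, with Dirichlet conditions.

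\subsection{The lattice}
For large $\beta$ let $J=\lfloor\eps^2\beta^4\rfloor$, and let $x_0=1+\sup_\Omega x_1$. On the tube
$$B=(x_0,x_0+J/\beta)\times(0,1/\beta)^{d-1}$$
consider the Dirichlet operator
\begin{equation}\label{eq:b}
b=-\Delta+\beta^2+\beta^2\sum_{i=1}^{J-1}\delta(x_1-x_0-i/\beta).
\end{equation}
We write $\xi_b$ and $c_b$ for the objects attached to $b$. In this section $\phi_k(t)=e^{\im tb}\phi_ke^{-\im tb}$. With $\N=\{1,2,\dots\}$, define
\begin{equation}\label{eq:kappa}
\kappa(t):=\eps^2\sum_{n\in\N^d}\frac1{(1+\pi^2|n|^2)^2}\int_0^{2\pi}e^{4\im\pi^2n_1^2t\sin\theta}\,\frac{d\theta}{2\pi}.
\end{equation}

\begin{proposition}[\textbf{Density fluctuations of the lattice}]\label{pro:lattice}\mbox{}\\
As $\beta\to\infty$ we have $\|b^{-1}\|\to0$ and $\|b^{-1}\|_2^2\to\kappa(0)$. For all $k,l\in\R^d$ and $t\in\R$,
\begin{equation}\label{eq:lattice}
c_b\big(\phi_k(t),\phi_l\big)\to\Id_{k_1=l_1}\,\kappa(k_1t),\qquad\big\|b^{-1/2}[\phi_l,\phi_k(t)]b^{-1/2}\big\|_2\to0 .
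\end{equation}
\end{proposition}

The proof is in Appendix~\ref{app:KP}. In view of~\eqref{eq:Lxi}, the second limit says that the lattice responds linearly to an applied potential.

\begin{lemma}[\textbf{Spectrum and response of the bath}]\label{lem:kappa}\mbox{}\\
We have $\kappa(t)=\int e^{\im\omega t}S(\omega)d\omega$ with $S(\omega)\geq c\eps^2(1+|\omega|)^{-3}$. Moreover,
\begin{equation}\label{eq:response}
\sup_{\mathrm{Re}\,\zeta\geq1}\left|\zeta\int_0^\infty e^{-\zeta t}\kappa(t)dt-\kappa(0)\right|\leq C_0\,\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
In terms of the Bessel function $J_0$ we have $\kappa(t)=\sum_ja_jJ_0(v_jt)$, where $v_j=4\pi^2j^2$ and $c\eps^2j^{-4}\leq a_j\leq C\eps^2j^{-2}$. The function $J_0(vt)$ has spectral density $\pi^{-1}(v^2-\omega^2)^{-1/2}\geq(\pi v)^{-1}$ on $(-v,v)$. Keeping the first $j$ with $v_j>|\omega|$ gives the lower bound.

The Laplace transform of $J_0(vt)$ is $(\zeta^2+v^2)^{-1/2}$. We may assume that $\omega=\mathrm{Im}\,\zeta\geq0$. Then $|\zeta+\im v|\geq|\zeta|$, so that
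$$ \frac{|\zeta|}{|\zeta^2+v_j^2|^{1/2}}\leq1+\frac{v_j^{1/2}}{|\zeta-\im v_j|^{1/2}}\leq1+\frac{Cj}{(1+|\omega-v_j|)^{1/2}} .$$
Multiply by $a_j$, sum, and use the Cauchy--Schwarz inequality. The series $\sum_j(1+|\omega-v_j|)^{-1}$ is bounded uniformly in $\omega$, because $|\omega-v_j|\geq(2\pi j-\sqrt\omega)^2$.
\end{proof}

\subsection{The limiting system}
Let $\cK=-\cK$ be a countable dense subset of the unit ball of $\R^d$, on which $k\mapsto k_1$ is injective and does not vanish. Let $\varsigma$ be an even probability measure on $\cK$ that charges every point. Until the end of Section~\ref{sec:ergodic} we set
$$ \widehat w_\eps:=\widehat w\,dk+\eps\varsigma,\qquad\nu:=g\,\widehat w_\eps,\qquad\nu_k:=\nu(\{k\}),$$
where $g\in[1/R,R]$. We take $\eps$ so small that $RC_0\eps^3\leq1/2$.

Let $\eta=(\eta_k)_{k\in\cK}$ be independent real centered stationary Gaussian processes with covariances $\kappa_k(t)=\kappa(k_1t)$, and let $\mathsf P$ be their law. For a finite family $\chi=(\chi_k)$ of real Schwartz functions, write $\eta[\chi]=\sum_k\int\chi_k\eta_k$. Let $\mu_0$, $\xi$ and $M$ refer to $h_\Omega$. Define
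$$ q_k:=\eta_k(0),\qquad y_k:=\xi(\phi_k)+q_k,\qquad \mathcal U:=\frac12\int y_k^2\,d\nu(k),\qquad d\Pi\propto e^{-\mathcal U}d\mu_0\,d\mathsf P,$$
with $q_k=0$ for $k\notin\cK$, and $\Pi$ normalized. The limiting system is
\begin{equation}\label{eq:limit}
\im\partial_tu=\Big(h_\Omega+\int y_k\phi_k\,d\nu(k)\Big)u,\qquad\partial_t\,\eta[\chi]=-\eta[\chi']-\sum_k\nu_ky_k\int\chi_k'\kappa_k .
\end{equation}
Using the $\alpha_j$ and the Hermite coefficients of the $\eta_k$, we view it as an ODE on $\R^\N$. Weak eigenfunctions for $\Pi$ are defined by~\eqref{eq:weak}, with the generator of~\eqref{eq:limit} and the test functions $E_ve^{\im\eta[\chi]}$, $v\in D(h_\Omega)$.

\begin{proposition}[\textbf{Limits of weak eigenfunctions}]\label{pro:limit}\mbox{}\\
Let $F_\beta$ be admissible in the supremum defining $\mathcal D_{\psi,f,R}(h_\Omega\oplus b,\widehat w_\eps)$, for a sequence $\beta\to\infty$. Along a subsequence, $g_\beta\to g$ and
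$$ \int F_\beta K\,d\widetilde\mu^{\,h_\Omega\oplus b}_{m_\beta}\longrightarrow\int FK\,d\mu_0\,d\mathsf P,$$
where $F$ is a weak eigenfunction for $\Pi$. Also, $1$ is a weak eigenfunction for $\Pi$, with $z=0$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Gaussian limit.} We may assume that $(g_\beta,m_\beta,z_\beta)\to(g,m,z)$. For self-adjoint $A$, the variable $\xi_b(A)$ is a sum of independent centered exponential variables, with coefficients at most $\|A\|\|b^{-1}\|$. By Lindeberg's theorem and~\eqref{eq:lattice}, any finite family of variables $\xi_b(\phi_k(t))$ converges in law, with all moments, to a Gaussian vector. In particular
$$ \xi_b(\phi_k(t))\to\eta_k(t)\quad(k\in\cK),\qquad M_b:=\xi_b(\phi_0)\to\eta_*,$$
where $\eta_*$ has variance $\kappa(0)$ and is independent of $\eta$. By Skorokhod's theorem we realize all lattice fields on one probability space, so that these limits hold in every $L^p$ for rational $t$. They then hold for all $t$, because the covariances are positive definite and therefore converge locally uniformly. Hence
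$$ \xi_b(A)\to\eta[\chi],\qquad\xi_b(\dot A)\to-\eta[\chi'],\qquad\text{where }A:=\sum_k\int\chi_k(t)\phi_k(t)\,dt .$$

Let $u$ have law $\mu_0$ and be independent of the lattice. In~\eqref{eq:cond} for $h_\Omega\oplus b$, the field in the box is $u^{m_\beta-M_b}$. It converges to $u^{m-\eta_*}$, together with its weight and with the quantities~\eqref{eq:shift}. The weighted law of the limit is
$$ \E\big[\widetilde\mu_{m-\eta_*}\big]=\vartheta(m-M)\,\mu_0,$$
where $\vartheta$ is the density of $\eta_*$.

\medskip

\noindent\textbf{Step 2. The original interaction decouples.} For Lebesgue-almost every $(k,l)$, the variables $\xi_b(\phi_k)$ and $\xi_b(\phi_l)$ are asymptotically independent of each other and of $M_b$. Computing second moments, we find
$$ \int\xi_b(\phi_k)^2\,\widehat w(k)dk\to\kappa(0)w(0),\qquad\int\xi_b(\phi_k)\,Y_k\,\widehat w(k)dk\to0$$
in $L^2$, where $Y_k$ is $\xi(\phi_k)$ or $\langle\phi_kv,u\rangle$, evaluated at the field in the box. Therefore $D\to\mathcal U+g\kappa(0)w(0)/2$, and $LE_v$ converges to its counterpart for~\eqref{eq:limit}. By~\eqref{eq:Lxi} and~\eqref{eq:lattice},
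$$ L\xi_b(A)\to-\eta[\chi']-\sum_k\nu_ky_k\int\chi_k'\kappa_k .$$

\medskip

\noindent\textbf{Step 3. Conclusion.} By Lemma~\ref{lem:generator} we may test $F_\beta$ against $E_ve^{\im\xi_b(A)}$. We have just shown that the factor multiplying $F_\beta$ converges in $L^1$. Take a weak-$\star$ limit and condition on the limiting fields, as in Lemma~\ref{lem:usc}. This gives a function $F_\infty$ with $|F_\infty|\leq1$, and $F=\vartheta(m-M)F_\infty$ has the required properties. The last claim follows by taking $F_\beta=1$, for arbitrary $m\in\R$, and integrating over $m$.
\end{proof}

\section{Ergodicity in contact with the bath}\label{sec:ergodic}

The goal of this section is the following statement, from which we will deduce Theorem~\ref{thm:classical}.

\begin{theorem}[\textbf{The mass is the only conserved quantity}]\label{thm:bath}\mbox{}\\
Every weak eigenfunction for $\Pi$ is a function of $M$.
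\end{theorem}

In the next two subsections $h=h_\Omega$, so that $\lambda_j\geq cj^{2/3}$, and $f$ denotes an arbitrary element of $D(h)$.

\subsection{Uniqueness for the limiting system}

\begin{proposition}[\textbf{Pathwise uniqueness}]\label{pro:unique}\mbox{}\\
Consider two random solutions of~\eqref{eq:limit} on a compact interval, equal at $t=0$. Suppose that their laws at time $t$ have densities bounded in $L^2(\Pi)$, uniformly in $t$. Then they coincide almost surely.
\end{proposition}

As in~\cite{NZZ26}, we compare the self-consistent potentials instead of the fields. We lose a logarithm of a cut-off, which is absorbed by an argument of Yudovich type.

\begin{proof}
By iteration and the time reversal $(u,\eta(s))\mapsto(\bar u,\eta(-s))$, we may work in a subinterval of $[0,1]$. A tilde marks the second solution, and $\delta$ the difference of the two. By the Cauchy--Schwarz inequality, \eqref{eq:moments} holds for the laws of $u(t)$ and $\tilde u(t)$. We write $|\cdot|$ for the norm of $L^2(\nu)$ in the variable $k$. For a parameter $a\geq1$, set
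$$ Y^2:=\int(|y|+|\tilde y|)^2dt<\infty,\qquad\|G\|_t^2:=\int_0^te^{-2as}|G(s)|^2ds .$$

\noindent\textbf{Step 1. The bath.} By continuity in mean square, the equation for $\eta$ holds for all Schwartz functions $\chi$. Using $\chi(\cdot-t+s)$ at time $s$, we get
\begin{equation}\label{eq:duhamel}
\delta\eta(t)[\chi]=-\sum_k\nu_k\int_0^t\delta y_k(s)\int\chi_k'(x)\kappa_k(x+t-s)\,dx\,ds .
\end{equation}
Integrate in $t$ and let $\chi_k$ tend to a Dirac mass. This gives
$$ \int_0^t\delta q_k(s)\,ds=\nu_k\int_0^t\big(\kappa_k(t-s)-\kappa_k(0)\big)\,\delta y_k(s)\,ds .$$
This is a causal convolution, and $|k_1|\leq1$, $\nu_k\leq R\eps$. The Laplace transform and~\eqref{eq:response} therefore yield $\|\delta q\|_t\leq\frac12\|\delta y\|_t$. With $\delta\xi=(\delta\xi(\phi_k))_k$, we conclude that
\begin{equation}\label{eq:y-xi}
\|\delta y\|_t\leq2\|\delta\xi\|_t .
\end{equation}

\noindent\textbf{Step 2. The field.} Replacing $\phi_k$ by $P_n\phi_kP_n$ in $\delta\xi(t)$ makes an error of norm $e_n(t)$, where
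$$ \E\,e_n(t)^2\leq C\|(1-P_n)h^{-1}\|_2\leq Cn^{-1/6}.$$
Write $A(t)=e^{\im th}Ae^{-\im th}$ and $v(t)=e^{\im th}u(t)$. For a deterministic finite rank operator $A$ we have, almost surely,
$$ \langle v(t),Av(t)\rangle=\langle u(0),Au(0)\rangle+\int_0^t\!\!\int y_l(s)\big\langle v(s),\im[\phi_l(s),A]v(s)\big\rangle\,d\nu(l)\,ds .$$
This follows from the equation if $A$ involves finitely many modes, and from~\eqref{eq:moments} in general. Iterating, we obtain the Dyson series
\begin{equation}\label{eq:dyson}
\langle u(t),P_n\phi_kP_nu(t)\rangle=\sum_{r\geq0}\int y_{l_1}(s_1)\cdots y_{l_r}(s_r)\Big(\xi(A_r)(u(0))+\Tr[h^{-1}A_r]\Big).
\end{equation}
Here $A_0=(P_n\phi_kP_n)(t)$ and $A_r=\im[\phi_{l_r}(s_r),A_{r-1}]$. The integral is over $0<s_r<\dots<s_1<t$, and against $\nu$ in each $l_i$. The remainder after $r$ iterations is at most $Y^r$ times a variable of mean square $C_nC^r/r!$, so it tends to zero.

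We have $\E|\xi(A_r)|^2\leq C^{r+1}$, uniformly in $n$. For the trace, note that $[h,\phi_l]=-\nabla\cdot(\nabla\phi_l)-(\nabla\phi_l)\cdot\nabla$. Therefore
$$[h^{-1},\phi_l]=h^{-1/2}Bh^{-1}-h^{-1}B^*h^{-1/2},\qquad\|B\|\leq C|l|,$$
and the $j$-th singular value of this commutator is at most $C|l|/j$. The operator $A_{r-1}$ is a sum of $2^{r-1}$ terms of rank at most $n$ and norm at most $C^r$. Hence, for $r\geq1$,
$$ \big|\Tr[h^{-1}A_r]\big|=\big|\Tr\big[[h^{-1},\phi_{l_r}(s_r)]A_{r-1}\big]\big|\leq C^r|l_r|\log n .$$
Subtract the series~\eqref{eq:dyson} for the two solutions, changing one factor at a time. Since $\nu$ has a finite second moment, we get
\begin{equation}\label{eq:osgood}
|\delta\xi(t)|\leq Ce^{CY}\log n\int_0^t|\delta y|+G_n(t)\Big(\int_0^t|\delta y|^2\Big)^{1/2}+e_n(t).
\end{equation}
Here $G_n(t)=\sum_{r\geq1}rY^{r-1}\|\xi(A_r)\|_{L^2}$, the norm being taken in $k$ and in the integration variables. The mean square of this norm is at most $C^r/r!$. So $\int G_n^2dt$ is bounded in probability, uniformly in $n$.

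\medskip

\noindent\textbf{Step 3. Conclusion.} Work on the event $\{Ce^{CY}\leq\Theta\}$, with $\Theta\geq1$, and choose $a=4\Theta\log n$. Insert~\eqref{eq:osgood} in~\eqref{eq:y-xi}. The first term is absorbed by Young's inequality, which leaves
$$ \|\delta y\|_t^2\leq32\int_0^tG_n(s)^2\|\delta y\|_s^2\,ds+32\|e_n\|_t^2 .$$
By Gronwall's lemma, $\int_0^\tau|\delta y|^2$ is at most $n^{8\Theta\tau-1/6}$ times a variable bounded in probability. Thus $\delta y=0$ on $[0,\tau]$ for $\tau=1/(50\Theta)$. Then $\delta\eta=0$ by~\eqref{eq:duhamel}, and $\delta u=0$ by the Dyson series for $\langle f,u(t)\rangle$. We repeat the argument on $[\tau,2\tau]$ and so on, on the same event, and finally let $\Theta\to\infty$.
\end{proof}

\subsection{Classification of eigenfunctions}

\begin{proof}[Proof of Theorem~\ref{thm:bath}]
By Proposition~\ref{pro:unique} and Lemma~\ref{lem:flow}, the system~\eqref{eq:limit} has a unique flow $\Phi_t$ preserving $\Pi$. A weak eigenfunction $F\neq0$ satisfies $F\circ\Phi_t=e^{-zt}F$, and so $|e^{zt}|=1$.

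\medskip

\noindent\textbf{Step 1. Incoming and outgoing waves.} Fix $k\in\cK$. For real $\varphi\in C_c^\infty(\R\setminus\{0\})$, let $\mathsf t_\varphi$ be the translation $\eta_k\mapsto\eta_k+\varphi$. It changes neither $y$ nor $\mathcal U$. By Lemma~\ref{lem:kappa}, $\varphi$ belongs to the Cameron--Martin space of $\eta_k$, and its norm there is the same as that of $\varphi_t=\varphi(\cdot+t)$.

Suppose that $\varphi$ is supported in $(-\infty,0)$, and let $x$ have law $\Pi$. For $t\geq0$, both $\mathsf t_{\varphi_t}\Phi_t(x)$ and $\Phi_t(\mathsf t_\varphi x)$ solve~\eqref{eq:limit}. By the Cameron--Martin formula their densities are bounded in $L^2(\Pi)$. They therefore coincide, and
$$ \int|F\circ\mathsf t_\varphi-F|\,d\Pi=\int|F\circ\mathsf t_{\varphi_t}-F|\,d\Pi\qquad(t\geq0).$$
Approximate $F$ in $L^2$ by a function of $u$ and of finitely many $\eta[\chi]$, with $\chi$ compactly supported. Such a function is invariant under $\mathsf t_{\varphi_t}$ for large $t$. So the right side tends to zero, and $F\circ\mathsf t_\varphi=F$. Negative times give the same conclusion for $\varphi$ supported in $(0,\infty)$.

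It follows that $F$ depends on $\eta$ only through the Gaussian linear functionals which annihilate all these translations. A linear functional of $\eta_k$ has the form $\eta_k[\chi]$, with $\widehat\chi$ square integrable against the spectral density. By Lemma~\ref{lem:kappa}, $\chi\in H^{-3/2}(\R)$. If $\chi$ annihilates all $\varphi$, it is supported at the origin. It is then a multiple of $\delta_0$, because $\delta_0'\notin H^{-3/2}$. Hence $F=F(u,q)$.

\medskip

\noindent\textbf{Step 2. Independence of $q$.} We adapt the classical argument showing that a stationary state with Maxwellian velocities is Gibbsian, see~\cite{OVY}. Let $v=\kappa(0)$ and
$$ a_k=v^{-1}\int\chi_k\kappa_k,\qquad a_k'=v^{-1}\int\chi_k'\kappa_k .$$
Choosing the even and odd parts of $\chi$ separately, we can make $a$ and $a'$ any finitely supported real sequences. Under $\mathsf P$ we have $\eta[\chi]=a\cdot q+\zeta$ and $\eta[\chi']=a'\cdot q+\zeta'$, with $(\zeta,\zeta')$ independent of $q$. Stationarity gives $\E\big[\eta[\chi]\eta[\chi']\big]=0$, so $\E[\zeta\zeta']=-v\,a\cdot a'$. Consequently
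$$ \E\big[Le^{\im\eta[\chi]}\,\big|\,u,q\big]=\im v\,\E[e^{\im\zeta}]\sum_ka_k'\big(\im a_k-q_k/v-\nu_ky_k\big)e^{\im a\cdot q}.$$
As $a'$ is arbitrary, \eqref{eq:weak} splits into the two identities
\begin{equation}\label{eq:split}
\int Fe^{\im a\cdot q}(L-z)E_f\,d\Pi=0,\qquad\int FE_f\big(\im a_k-q_k/v-\nu_ky_k\big)e^{\im a\cdot q}\,d\Pi=0 .
\end{equation}
Given $u$ and $(q_l)_{l\neq k}$, the variable $q_k$ has a Gaussian density $p\propto e^{-\mathcal U-q_k^2/2v}$. The second identity says that, almost surely, $\int F\,\partial_{q_k}(e^{\im a_kq_k}p)\,dq_k=0$ for all $a_k$. Thus $p\,\partial_{q_k}F=0$ as a distribution, and $F$ does not depend on $q_k$. By Kolmogorov's zero-one law, $F=F(u)$.

\medskip

\noindent\textbf{Step 3. Removing the interaction.} For real $\varphi_1,\dots,\varphi_n\in C(\overline\Omega)$ and $\Psi=\Psi(\xi(\varphi_1),\dots,\xi(\varphi_n))$, set
$$ \Lambda(\Psi):=\int F\Big(\Psi\,(X_h-z)E_f-\sum_j\partial_j\Psi\;X_{\varphi_j}E_f\Big)d\mu_0 .$$
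We use the same notation when $\Psi$ also depends on $D=\frac12\int\xi(\phi_k)^2d\nu$. The sum then includes an integral against $\nu$. The point is that $\Lambda$ is linear in $\Psi$.

The first identity in~\eqref{eq:split} says that $\Lambda(e^{-\mathcal U})=0$ for almost every $q$. This expression is continuous in $q\in\ell^2(\cK,\nu)$, a space in which the law of $q$ has full support. Hence
$$ \Lambda\big(e^{-D-\xi(\varphi)}\big)=0\quad\text{for all finite sums }\varphi=\sum\nu_kq_k\phi_k .$$
The left side is entire in the $q_k$, because $|e^{-D-\xi(\varphi)}|\leq\exp(\frac12\sum\nu_k|q_k|^2)$. So we may take the $q_k$ imaginary. The $\phi_k$, $k\in\cK$, span a dense subspace of $C(\overline\Omega)$, since the Fourier transform of a measure on $\overline\Omega$ is analytic. Therefore $\Lambda(e^{-D+\im\xi(\varphi)})=0$ for every real $\varphi\in C(\overline\Omega)$. By Fourier superposition and a cut-off, $\Lambda(e^{-D}\Psi)=0$ for all $\Psi\in C^1_b$.

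Apply this to $\Psi e^{D'}\vartheta(D'/n)$, where $D'$ is a Riemann sum for $D$ and $\vartheta\in C_c^\infty(\R)$ equals $1$ near $0$. Let $D'\to D$, and then $n\to\infty$. By~\eqref{eq:moments} we obtain
$$ \Lambda(\Psi)=0\quad\text{for all }\Psi\in C^1_b .$$

Let $h_*=h-V$ be the Dirichlet Laplacian on $\Omega$, and let $\mu_*$ and $\xi_*$ be attached to it. Since $h-pV>0$ for some $p>1$, we have $e^{\xi(V)}\in L^p(\mu_0)$. Moreover $\mu_*\propto e^{\xi(V)}\mu_0$, and $\xi(A)-\xi_*(A)$ is the constant $\Tr[Ah_*^{-1}Vh^{-1}]$. After a truncation we may thus take $\Psi=e^{\xi(V)}$ and $\Psi=\xi_*(\varphi)e^{\xi(V)}$. For all $f$, and with $A=\varphi$, this gives
\begin{align}
\int F\,(X_{h_*}-z)E_f\,d\mu_*&=0,\label{eq:lin1}\\
\int F\,\big(\xi_*(A)(X_{h_*}-z)E_f-X_AE_f\big)\,d\mu_*&=0.\label{eq:lin2}
\end{align}

\noindent\textbf{Step 4. Resonances of the Laplacian.} Differentiating $\int F(u)E_f(e^{-\im th_*}u)d\mu_*$ in $t$, we deduce from~\eqref{eq:lin1} that $F(e^{-\im th_*}u)=e^{-zt}F(u)$. By a change of variables, \eqref{eq:lin2} then holds for $A=e^{\im th_*}\varphi e^{-\im th_*}$. Average against $e^{-\im\omega t}$ over long times. We obtain~\eqref{eq:lin2} for the operator $A_\omega$ which keeps only the matrix elements of $\varphi$ between eigenvalues differing by $\omega$.

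Put a corner of $\Omega$ at the origin. The eigenfunctions of $h_*$ are $s_j\propto\prod_i\sin(\pi j_ix_i/\ell_i)$, $j\in\N^d$. Fix $j,l$ with $j_i\neq l_i$ for all $i$, and take
$$ \varphi=\prod_i\cos\big(\pi(j_i-l_i)x_i/\ell_i\big),\qquad\omega=\pi^2\sum_i(j_i^2-l_i^2)/\ell_i^2 .$$
Suppose that $\langle s_{j'},A_\omega s_{l'}\rangle\neq0$. Rational independence gives $j_i'^2-l_i'^2=j_i^2-l_i^2$ for all $i$. The choice of $\varphi$ forces $|j_i-l_i|$ to equal either $|j_i'-l_i'|$ or $j_i'+l_i'$. The second case would give $|j_i'-l_i'|=j_i+l_i>j_i'+l_i'$, which is impossible. The first gives $(j_i',l_i')=(j_i,l_i)$. Hence $A_\omega=2^{-d}|s_j\rangle\langle s_l|$.

For $A=|s_j\rangle\langle s_l|$, use~\eqref{eq:lin1} with the test function $\xi_*(A)E_f$ and subtract~\eqref{eq:lin2}. The result is $\int FK_{A,f}\,d\mu_*=0$, where $K_{A,f}$ is built from $h_*$. The admissible pairs $\{j,l\}$ form a connected graph on $\N^d$. By Lemma~\ref{lem:rot}, $F$ is a function of $\xi_*(\Id)$, which differs from $M$ by a constant.
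\end{proof}

\subsection{The category argument}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Let $\psi,f$ run over a countable dense subset of $C_c^\infty(\R^d)$, and let $R\in\N$. Define $\cG$ as the intersection of the sets
$$ \mathcal O_{\psi,f,R}=\big\{(V,w)\in\cV\times\cW:\ \mathcal D_{\psi,f,R}(-\Delta+V,\widehat w)<1/R\big\}.$$
They are open by Lemma~\ref{lem:usc}.

\medskip

\noindent\textbf{Step 1. Density.} We use the following fact: if $0\leq A_n\leq B\in\gS^2$ and $A_n\to A$ weakly, then $A_n\to A$ in $\gS^2$. Indeed $A_n=B^{1/2}C_nB^{1/2}$ with $\|C_n\|\leq1$, and $B^{1/2}$ can be approximated in $\gS^4$ by finite rank operators.

Fix $(V,w)$ and a small $\eps$. Choose $\Omega$ so large that $V\geq1/\eps$ outside $\Omega$, that $\|h^{-1}-h_\Omega^{-1}\|_2\leq\eps$, and that any two potentials agreeing on $\Omega$ are $\eps$-close in $C^\infty_{\rm loc}$. Proposition~\ref{pro:limit}, Theorem~\ref{thm:bath} and the first part of Lemma~\ref{lem:rot} show that
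$$ \mathcal D_{\psi,f,R}(h_\Omega\oplus b,\widehat w_\eps)\xrightarrow[\beta\to\infty]{}0 .$$
Fix $\beta\geq1/\eps$ such that this quantity is less than $1/R$ and $\|b^{-1}\|_2\leq C\eps$.

It remains to smooth out the construction. Let $0\leq\chi\leq1$ be smooth and compactly supported, equal to $1$ on $B$ and to $0$ on $\Omega$. Then $\widetilde V=(1-\chi)V+\chi\beta^2$ belongs to $\cV$. Add to it $\chi$ times a non-negative mollification of the barriers in~\eqref{eq:b}. Add also a large multiple of a bounded smooth non-negative function that vanishes exactly on $\overline{\Omega\cup B}$. Let the multiple tend to infinity, using monotone convergence of forms, and then remove the mollification. By the fact above, a diagonal sequence $V_n\in\cV$ satisfies
$$ V_n=V\text{ on }\Omega,\qquad V_n\geq1/\eps\text{ outside }\Omega,\qquad h_n^{-1}\to(h_\Omega\oplus b)^{-1}\text{ in }\gS^2 .$$
Mollifying $\varsigma$ gives $w_n\in\cW$ with $\widehat w_n\to\widehat w_\eps$ narrowly, and each norm of $w_n-w$ is $O(\eps)$. By Lemma~\ref{lem:usc}, $(V_n,w_n)\in\mathcal O_{\psi,f,R}$ for large $n$. Since $\eps$ is arbitrarily small, this set is dense. By Baire's theorem, so is $\cG$.

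\medskip

\noindent\textbf{Step 2. Weak mixing.} Let $(V,w)\in\cG$. The quantities $\mathcal D_{\psi,f,R}$ increase with $R$, so they all vanish. The space $C_c^\infty$ is a core for $h$. By polarization and density, every weak eigenfunction $F$ for $\mu_{g,m}$ therefore satisfies the hypothesis of Lemma~\ref{lem:rot}, and is constant. Taking $G=1$ in~\eqref{eq:weak} gives $zF=0$. Lemma~\ref{lem:flow} now provides the unique flow.

If $F\in L^2(\mu_{g,m})$ is an eigenfunction of the flow, then $|F|$ is invariant. Hence each $F\Id_{|F|\leq n}$ is a weak eigenfunction, and $F$ is constant. The absence of non-constant eigenfunctions is equivalent to~\eqref{eq:mixing}.
\end{proof}

\section{From weak mixing to quantum thermalization}\label{sec:quantum}

We return to $h=-\Delta+V$ and $\nu=g\widehat w\,dk$. On the bosonic Fock space, define
$$ \widehat\xi(A):=\frac{d\Gamma(A)-\Tr[A\gamma_T]}T,\qquad\mathbb H:=d\Gamma(h)+\frac T2\int\widehat\xi(\phi_k)^2\,d\nu(k).$$
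On $\gh^N$, the operators $\mathbb H$ and $H_N$ differ by a constant. We have $\gamma_T\leq Th^{-1}$ and, by dominated convergence,
\begin{equation}\label{eq:small}
T^{-2}\Tr\gamma_T\to0,\qquad\eps_T:=T^{-1}\|e^{-h/3T}\|_2\to0 .
\end{equation}

\subsection{The canonical ensemble}
The following input holds for all $(V,w)\in\cV\times\cW$. Its first part is a counterpart, for our traps, of the main result of~\cite{DR}.

\begin{proposition}[\textbf{Classical limit and high modes at fixed $N$}]\label{pro:static}\mbox{}\\
In the regime~\eqref{eq:regime} we have $\|T^{-r}(\Gamma^c)^{(r)}\|_2\leq C^r$ for all $r\geq1$, and
$$ \frac{r!}{T^r}(\Gamma^c)^{(r)}\rightharpoonup\int|u^{\otimes r}\rangle\langle u^{\otimes r}|\,d\mu_{g,m}(u)\quad\text{weakly in }\gS^2 .$$
Moreover, uniformly in $n\geq0$ and in self-adjoint operators $A$,
\begin{equation}\label{eq:tail}
\Tr\big[\Gamma^c\,\widehat\xi(A-P_nAP_n)^2\big]\leq C\|A\|^2\big(\|(1-P_n)h^{-1}\|_2+o(1)\big).
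\end{equation}
\end{proposition}

\begin{proof}
Let $Z_0=\Tr e^{-d\Gamma(h)/T}$ and $m_T=(N-\Tr\gamma_T)/T$. For an observable $\mathbb O$ that conserves the particle number,
\begin{equation}\label{eq:fourier}
\frac T{Z_0}\Tr_{\gh^N}\big[\mathbb Oe^{-\mathbb H/T}\big]=\int_{-\pi T}^{\pi T}e^{-\im sm_T}\langle\mathbb O\rangle_s\frac{ds}{2\pi},\qquad\langle\mathbb O\rangle_s:=\frac1{Z_0}\Tr\big[\mathbb O\,e^{\im s\widehat\xi(\Id)}e^{-\mathbb H/T}\big].
\end{equation}

\noindent\textbf{Step 1. Random field representation.} Let $\ell\in6\N$. Let $\sigma_1,\dots,\sigma_\ell$ be independent real centered Gaussian fields with covariance $gw(x-y)/(\ell T^2)$. Put
$$ U=e^{\im s/T}\prod_{j=1}^\ell e^{-h/2\ell T}e^{\im\sigma_j}e^{-h/2\ell T},\qquad U_0=e^{-h/T},\qquad\bar\sigma=s+T\sum_j\sigma_j,$$
$$ \gamma=U(1-U)^{-1},\qquad\cZ=e^{-\im\Tr[\bar\sigma\gamma_T]/T}\,\frac{\det(1-U_0)}{\det(1-U)} .$$
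The law of $\bar\sigma$ depends on neither $\ell$ nor $T$. Apply Trotter's formula, and write each interaction factor as a Gaussian average. This gives
$$ \langle\mathbb O\rangle_s=\lim_{\ell\to\infty}\E\big[\cZ\,\omega_\gamma(\mathbb O)\big].$$
The convergence holds in trace norm on each sector, where the interaction is bounded. The sum over sectors is dominated by the free one. Here $\omega_\gamma$ is given by Wick's rule: its $r$-particle density matrix is $\gamma^{\otimes r}$, and
\begin{equation}\label{eq:wick}
T^2\omega_\gamma\big(\widehat\xi(A)^2\big)=\big(\Tr[A(\gamma-\gamma_T)]\big)^2+\Tr[A\gamma A(1+\gamma)].
\end{equation}
All bounds below are uniform in $\ell$. The heat kernel is positive, so $|U(x,y)|\leq U_0(x,y)$. Hence
\begin{equation}\label{eq:HS}
\|\gamma\|_2\leq\|\gamma_T\|_2\leq T\|h^{-1}\|_2 .
\end{equation}

\noindent\textbf{Step 2. Decay in $s$.} Expand $-\log\det(1-U)=\sum_n n^{-1}\Tr U^n$ in terms of heat kernels. This gives
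$$ \log|\cZ|=-\int\big(1-\cos(ns/T+\Sigma)\big)\,d\mathcal L\leq0 .$$
Here $\mathcal L$ is a positive measure on discrete loops, which gives mass $n^{-1}\Tr U_0^n$ to the loops with $n\ell$ points. The phase $\Sigma$ is the sum of the fields along the loop, and $\E\Sigma^2\leq gw(0)n^2/T^2$. Since $\sum_nne^{-nx}\leq x^{-2}$, the variable $Y=\frac12\int\Sigma^2d\mathcal L$ has mean at most $gw(0)\|h^{-1}\|_2^2$. It is a non-negative quadratic form in Gaussian variables, so $\E e^{2\delta Y}\leq2$ for some fixed $\delta\in(0,1]$. From $1-\cos(x+y)\geq\frac\delta2(1-\cos x)-\frac\delta2y^2$ we get
$$ |\cZ|\leq e^{\delta Y}\prod_j\left|\frac{1-e^{-\lambda_j/T}}{1-e^{(\im s-\lambda_j)/T}}\right|^{\delta/2}.$$
For $|s|\leq\pi T$, the $j$-th quotient is at most $\min(1,C_j/|s|)$. Hence, with $\langle s\rangle=1+|s|$,
\begin{equation}\label{eq:decay}
\E|\cZ|^2\leq C_p\langle s\rangle^{-p}\quad\text{for every }p .
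\end{equation}

\noindent\textbf{Step 3. High modes.} In this step, $\lesssim$ denotes a bound on the $L^4$ norm with respect to the fields. We claim that, for deterministic $B\in\gS^2$,
\begin{equation}\label{eq:ito}
\|(U-U_0)B\|_2+\|B(U-U_0)\|_2\lesssim\langle s\rangle T^{-1}\|B\|_2 .
\end{equation}
It is enough to treat the first term, with $s=0$ and $\|B\|_2=1$. Number the factors in the order in which they act, and let $\delta_j$ be the difference after $j$ factors. Then $\|\delta_j\|_2\leq2$ and
$$ \|\delta_j\|_2\leq\|e^{-h/2\ell T}\delta_{j-1}+Y_j\|_2,\qquad Y_j=(1-e^{-\im\sigma_j})e^{-(2j-1)h/2\ell T}B .$$
The variable $Y_j$ is independent of $\delta_{j-1}$. With $v=gw(0)/(\ell T^2)$, it satisfies $\|\E Y_j\|_2\leq v$ and $\E\|Y_j\|_2^4\leq3v^2$. Expanding the powers,
$$ \E\|\delta_j\|_2^2\leq\E\|\delta_{j-1}\|_2^2+Cv,\qquad\E\|\delta_j\|_2^4\leq\E\|\delta_{j-1}\|_2^4+Cv\,\E\|\delta_{j-1}\|_2^2+Cv^2 .$$
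Thus $\E\|\delta_\ell\|_2^4\leq C(\ell v)^2$, which proves~\eqref{eq:ito}.

Split $U=U^{(3)}U^{(2)}U^{(1)}$ into independent thirds, and let $S=e^{-h/3T}$. Each $U^{(i)}-S$ obeys~\eqref{eq:ito}, and $\|U^{(i)}\|_2\leq\|S\|_2=T\eps_T$. The identity
$$ U-U_0=U^{(3)}U^{(2)}(U^{(1)}-S)+U^{(3)}(U^{(2)}-S)S+(U^{(3)}-S)S^2$$
then gives
\begin{equation}\label{eq:thirds}
\|U-U_0\|_2\lesssim\langle s\rangle\eps_T,\qquad\|U-U_0\|_1\lesssim\langle s\rangle T\eps_T^2 .
\end{equation}
Let $Q=1-P_n$. Expand $\gamma-\gamma_T=(1+\gamma)(U-U_0)(1+\gamma_T)$, and the same product in reverse order. By~\eqref{eq:HS}, \eqref{eq:ito} and~\eqref{eq:thirds},
\begin{equation}\label{eq:trace}
\|(\gamma-\gamma_T)Q\|_1+\|Q(\gamma-\gamma_T)\|_1\lesssim\langle s\rangle T\big(\|Qh^{-1}\|_2+\eps_T\big).
\end{equation}
For the operator $A-P_nAP_n=QA+P_nAQ$, the right side of~\eqref{eq:wick} is at most $C\|A\|^2$ times
$$ \big(\|(\gamma-\gamma_T)Q\|_1+\|Q(\gamma-\gamma_T)\|_1\big)^2+\|\gamma\|_2\big(\|\gamma Q\|_2+\|Q\gamma\|_2\big)+\|\gamma\|_1 .$$
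We bound these terms by~\eqref{eq:trace}, taking $Q=1$ for the last one. With~\eqref{eq:small} and~\eqref{eq:decay} we obtain
\begin{equation}\label{eq:tail-s}
\big|\big\langle\widehat\xi(A-P_nAP_n)^2\big\rangle_s\big|\leq C\langle s\rangle^{-2}\|A\|^2\big(\|Qh^{-1}\|_2+o(1)\big).
\end{equation}

\noindent\textbf{Step 4. The limit at fixed $s$.} Let $X=(U-U_0)(1+\gamma_T)$, so that $1-U=(1-X)(1-U_0)$. With the regularized determinant $\det_2$, which is continuous on $\gS^2$~\cite{Si},
$$ 1+\gamma=(1+\gamma_T)(1-X)^{-1},\qquad\cZ={\det}_2(1-X)^{-1}\exp\big(\Tr X-\im\Tr[\bar\sigma\gamma_T]/T\big).$$
Let $U_1$ be the part of $U$ that is linear in $s$ and the fields:
$$ U_1=\frac{\im s}TU_0+\im\sum_je^{-t_jh}\sigma_je^{-(1/T-t_j)h},\qquad0<t_j<1/T .$$
By cyclicity, $\Tr[U_1(1+\gamma_T)]=\im\Tr[\bar\sigma\gamma_T]/T$. Along each path, the phase in the kernel of $U$ is a Gaussian variable of size $O(1/T)$. Hence the kernel of $U-U_0-U_1$ is at most $C_sT^{-2}U_0(x,y)$ in root mean square. The exponent in $\cZ$ is therefore $O(T^{-2}\Tr\gamma_T)$, and it tends to zero.

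By the same bound, $T(U-U_0-U_1)u_j\to0$. By independence of the fields and strong continuity of $e^{-th}$, $TU_1u_j-\im\bar\sigma u_j\to0$ in mean square. Also $\|XQ\|_2\lesssim\langle s\rangle(\eps_T+\|Qh^{-1}\|_2)$, by~\eqref{eq:ito} and~\eqref{eq:thirds}. Altogether, $X-\im\bar\sigma h^{-1}\to0$ in $\gS^2$, in probability. The operator $1-\im\bar\sigma h^{-1}$ is injective, because $h-\im\bar\sigma$ has positive real part. So it is invertible.

Let $\widehat O=T^{-r}a^\dagger(f)^ra(f)^r$ and $O=|\langle f,u\rangle|^{2r}$. Since $|\cZ|\leq1$ and~\eqref{eq:HS} holds, bounded convergence gives
$$ \langle\widehat O\rangle_s\to r!\,\E\left[\frac{\langle f,h^{-1}(1-\im\bar\sigma h^{-1})^{-1}f\rangle^r}{{\det}_2(1-\im\bar\sigma h^{-1})}\right]=\int O\,e^{\im sM-D}d\mu_0 .$$
To check the equality, replace $\bar\sigma$ by $P_n\bar\sigma P_n$, compute the Gaussian integrals, and let $n\to\infty$.

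\medskip

\noindent\textbf{Step 5. Conclusion.} By~\eqref{eq:decay} we may pass to the limit in~\eqref{eq:fourier}. Fourier inversion and continuity in $m$ give
$$ \frac T{Z_0}\Tr_{\gh^N}\big[\widehat Oe^{-\mathbb H/T}\big]\to\int O\,e^{-D}d\widetilde\mu_m .$$
For $r=0$ the limit is positive, so we may divide by this quantity. The bound in $\gS^2$ then follows from~\eqref{eq:HS} and~\eqref{eq:decay}, and~\eqref{eq:tail} follows from~\eqref{eq:tail-s}. Weak convergence follows because the operators $|f^{\otimes r}\rangle\langle f^{\otimes r}|$ span a dense subspace of $\gS^2(\gh^r)$.
\end{proof}

\subsection{Dynamics and conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Write $\mu=\mu_{g,m}$. Let $0\leq\Xi_T\leq\Gamma^c$ be arbitrary, and let $\Xi_T(t)=e^{-\im tH_N}\Xi_Te^{\im tH_N}$. Then $0\leq\Xi_T(t)\leq\Gamma^c$ for all $t$, so the bounds of Proposition~\ref{pro:static} apply at all times.

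\medskip

\noindent\textbf{Step 1. Wigner measures.} As in~\cite{AN}, we use the field and Weyl operators
$$ \widehat\varphi(f)=T^{-1/2}\big(a(f)+a^\dagger(f)\big),\qquad\widehat E_f=e^{\im\widehat\varphi(f)} .$$
Normal ordering gives
$$ \Tr[\Xi\,\widehat E_f]=e^{-\|f\|^2/2T}\sum_{r\geq0}\frac{(-1)^r}{r!\,T^r}\big\langle f^{\otimes r},\Xi^{(r)}f^{\otimes r}\big\rangle .$$
For $0\leq\Xi\leq\Gamma^c$ these functions are equicontinuous on $\gh$. On finite-dimensional subspaces they are entire in the real coordinates, with uniform bounds. Along a subsequence they therefore converge, together with their derivatives. The limit is positive definite, because $\widehat E_f^*\widehat E_{f'}=\widehat E_{f'-f}+O(1/T)$. The same holds for $\Gamma^c-\Xi$, and the sum of the two limits is $\int E_fd\mu$. By Bochner's theorem, the limit has the form $\int E_fF\,d\mu$ with $0\leq F\leq1$. Differentiating in $f$, we see that expectations of $\widehat E_f$ times a polynomial in the field operators converge to their classical values.

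\medskip

\noindent\textbf{Step 2. The Liouville equation.} Let $f\in D(h)$. From
$$\widehat E_f^*\,d\Gamma(A)\,\widehat E_f=d\Gamma(A)+\widehat\varphi(\im Af)+T^{-1}\langle f,Af\rangle$$
we deduce
$$ \im[\mathbb H,\widehat E_f]=\im\widehat E_f\Big(\widehat\varphi(\im hf)+\int\widehat\varphi(\im\phi_kf)\,\widehat\xi(\phi_k)\,d\nu(k)+T^{-1}\mathcal R\Big).$$
The remainder $\mathcal R$ consists of terms linear in $\widehat\xi(\phi_k)$ and of polynomials of degree at most two in the field operators. Thus $\Tr[\Gamma^c\mathcal R^*\mathcal R]\leq C_f$. These identities hold on $D(d\Gamma(h))\cap D(d\Gamma(\Id)^2)$, which $\widehat E_f$ preserves. They may be used under the trace, since $\Gamma^c$ has finite energy moments.

By the Cauchy--Schwarz inequality and~\eqref{eq:tail} with $n=0$, the functions $t\mapsto\Tr[\Xi_T(t)\widehat E_f]$ are uniformly Lipschitz. Along a subsequence they converge to $\int E_fF_t\,d\mu$, for all $f$ and locally uniformly in $t$, with $0\leq F_t\leq1$. Replace $\widehat\xi(\phi_k)$ by $\widehat\xi(P_n\phi_kP_n)$ in the commutator. By~\eqref{eq:tail}, the error in the expectation is at most $C_f(\|(1-P_n)h^{-1}\|_2+o(1))^{1/2}$, uniformly in $t$. What remains is covered by Step~1. Letting $T\to\infty$ and then $n\to\infty$, we find
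$$ \frac d{dt}\int F_t\,E_f\,d\mu=\int F_t\,LE_f\,d\mu .$$
By Theorem~\ref{thm:classical} and Lemma~\ref{lem:flow}, $F_t=F_0\circ\Phi_{-t}$.

\medskip

\noindent\textbf{Step 3. Long times.} Let $O$ and $\widehat O$ be as in the previous proof. Set $\bar O=\int Od\mu$ and $O_t=O\circ\Phi_t-\bar O\in L^2(\mu)$. The sequence $\Xi_T$ was arbitrary, so for fixed $\tau$
\begin{align*}
\limsup_{T\to\infty}\sup_{0\leq\Xi\leq\Gamma^c}\frac1\tau\int_0^\tau\big|\Tr[\Xi(t)(\widehat O-\bar O)]\big|\,dt&\leq\sup_{\|F\|_{L^2(\mu)}\leq1}\frac1\tau\int_0^\tau|\langle F,O_t\rangle|\,dt\\
&\leq\left(\frac1{\tau^2}\int_0^\tau\!\!\int_0^\tau|\langle O_t,O_{t'}\rangle|^2dt\,dt'\right)^{1/4}.
\end{align*}
In the last step we bounded the operator norm of $\tau^{-1}\int_0^\tau|O_t\rangle\langle O_t|dt$ by its Hilbert--Schmidt norm. By~\eqref{eq:mixing}, the right side tends to zero as $\tau\to\infty$.

The set $\{0\leq\Xi\leq\Gamma^c\}$ is invariant under the evolution. Covering $[0,\tau_T]$ by intervals of length $\tau$ therefore proves Item~(2) for $A=|f^{\otimes r}\rangle\langle f^{\otimes r}|$. For Item~(1), apply the estimate to the two stationary operators
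$$ \Xi^\pm=\frac1Z\sum_{j:\ \pm\langle\Psi_j,(\widehat O-\bar O)\Psi_j\rangle>0}e^{-\mathcal E_j/T}\,|\Psi_j\rangle\langle\Psi_j| .$$
Finally, if $A$ is self-adjoint then $|\Tr[A\,\Xi^{(r)}]|\leq\Tr[|A|\,\Xi^{(r)}]$. By Proposition~\ref{pro:static}, both averages in the theorem are thus at most $C\|A\|_2$. The result extends to all $A\in\gS^2$ by linearity and density.
\end{proof}

\appendix

\section{Flows and the Liouville equation}

Let $\Pi$ be a probability measure on $\R^\N$, and let $L=\sum_jv_j\partial_j$ with $v_j\in L^2(\Pi)$. Assume that $\int LG\,d\Pi=0$ for all cylindrical $G\in C_b^1$. Dominated solutions of $\dot x=v(x)$, unique flows and weak eigenfunctions are defined as above. The Liouville equation is
\begin{equation}\label{eq:liouville}
\frac d{dt}\int F_t\,G\,d\Pi=\int F_t\,LG\,d\Pi\quad\text{for all cylindrical }G\in C^1_b .
\end{equation}
We use the superposition principle of Ambrosio and Trevisan~\cite[Theorem~7.1]{AT}, in the following special case. If $F_t\Pi$ is a weakly continuous curve of probability measures on a compact time interval, with $F_t$ uniformly bounded and solving~\eqref{eq:liouville}, then there is a random solution of $\dot x=v(x)$ whose law at time $t$ is $F_t\Pi$. This principle was applied to Gibbs measures in~\cite{AFS}. The next lemma is a standard consequence.

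\begin{lemma}[\textbf{Uniqueness criteria}]\label{lem:flow}\mbox{}\\
Let \emph{(U)} be the property that two dominated solutions on the same probability space, equal at time $0$, coincide almost surely.
\begin{enumerate}
\item If \emph{(U)} holds, there is a unique flow, and every bounded weakly continuous solution of~\eqref{eq:liouville} is $F_t=F_0\circ\Phi_{-t}$. In particular, weak eigenfunctions satisfy $F\circ\Phi_t=e^{-zt}F$.
\item If every weak eigenfunction with $z\in\R\setminus\{0\}$ vanishes, then \emph{(U)} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the superposition principle to $F_t=1$, and concatenate over unit time intervals. This gives a solution $X$ on $\R$ with law $\Pi$ at each time.

(1) Two copies of $X$ that are independent given their common value at $0$ must coincide. So $X(t)=\Phi_t(X(0))$ for some measure-preserving maps $\Phi_t$. By (U), every dominated solution has this form. Applying this to $X(s+\cdot)$ gives the group law. For the second claim, take real and imaginary parts, add a constant and normalize, so that the $F_t\Pi$ are probability measures. They are the marginals of a dominated solution, so they are transported by $\Phi_t$. For a weak eigenfunction, take $F_t=e^{zt}F$.

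(2) Consider two dominated solutions on $[0,\tau]$, equal at $0$. Extend each to $[0,\infty)$ by concatenating it with $X$, conditioned to start at its endpoint. Given an event $\mathcal A$, let $F_t\Pi$ be the difference of their laws at time $t$, restricted to $\mathcal A$. Then $F_t$ is bounded, solves~\eqref{eq:liouville}, and $F_0=0$. For $z>0$, the function $\int_0^\infty e^{-zt}F_t\,dt$ is a weak eigenfunction, so it vanishes. Hence $F_t=0$ for all $t$. As $\mathcal A$ is arbitrary, the two solutions coincide. Negative times are treated with $z<0$.
\end{proof}

\section{Asymptotics for the Kronig--Penney lattice}\label{app:KP}

We prove Proposition~\ref{pro:lattice}. In the variable $y=\beta(x-(x_0,0,\dots,0))$ we have
$$ b=\beta^2(1+\mathsf K-\Delta_\perp),\qquad\mathsf K=-\partial_{y_1}^2+\beta\sum_{i=1}^{J-1}\delta_i\quad\text{on }(0,J),$$
where $\Delta_\perp$ is the Dirichlet Laplacian on $(0,1)^{d-1}$. In particular $\|b^{-1}\|\leq\beta^{-2}$. The space $L^2(B)$ is the orthogonal sum of the ranges of the isometries
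$$ \iota_n:\C^J\to L^2(B),\qquad\iota_nc=c_{\lfloor y_1\rfloor}\prod_{i=1}^d\sqrt2\sin(\pi n_iy_i),\qquad n\in\N^d .$$
For operators $A$ and matrices $A_n$, bounded uniformly in $\beta$, we write $A\sim(A_n)$ if $\|A\iota_n-\iota_nA_n\|_2=o(\sqrt J)$ for each fixed $n$. This relation is compatible with sums and products.

\medskip

\noindent\textbf{Step 1. Bloch bands.} Fix $j\geq1$. For large $\beta$, the equation
$$ \beta\sin p=2p\big((-1)^j\cos\theta-\cos p\big)$$
has a unique solution $p=p_j(\theta)$ near $j\pi$, which is analytic in $(1/\beta,\cos\theta)$. It satisfies $p<j\pi$ for $0<\theta<\pi$, and
\begin{equation}\label{eq:band}
p_j(\theta)^2=j^2\pi^2\big(1-4\beta^{-1}(1-\cos\theta)\big)+O(\beta^{-2})\quad\text{in }C^2 .
\end{equation}
Let $\theta=\theta_l=\pi l/J$ with $1\leq l<J$, and let $a_i=(-1)^{ji}\sin(i\theta)$. The function
$$ \psi(i+y)=a_i\sin(p(1-y))+a_{i+1}\sin(py),\qquad0\leq y\leq1,\quad0\leq i<J,$$
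is continuous and vanishes at $0$ and $J$. Its derivative jumps by $\beta\psi(i)$ at $i$. Hence $\mathsf K\psi=p^2\psi$. Moreover,
$$ \psi(i+y)=2(-1)^j\sin(\theta/2)\cos\big((i+\tfrac12)\theta\big)\sin\big(j\pi(i+y)\big)+O(1/\beta).$$
The normalized vectors $e_l\propto(\cos((i+\frac12)\theta_l))_i$, $0\leq l<J$, form an orthonormal basis of $\C^J$. We have shown that, for $l\geq1$, $\iota_ne_l$ is within $O(1/(\beta\theta_l))$ of an eigenvector of $b$ with eigenvalue $\mathsf E_n(\theta_l)$, where
$$ \mathsf E_n(\theta)=\beta^2\big(1+p_{n_1}(\theta)^2+\pi^2(|n|^2-n_1^2)\big).$$
Consequently
\begin{equation}\label{eq:calculus}
\beta^2b^{-1}\sim\big((1+\pi^2|n|^2)^{-1}\big),\qquad e^{\im tb}\sim\Big(\sum_le^{\im t\mathsf E_n(\theta_l)}|e_l\rangle\langle e_l|\Big).
\end{equation}

\noindent\textbf{Step 2. Traces.} Compare $\mathsf K$ with the cases $\beta=0$ and $\beta=\infty$. Its $i$-th eigenvalue lies between $(\pi i/J)^2$ and $(\pi\lceil i/J\rceil)^2$. So exactly $J$ eigenvalues lie in $((j-1)^2\pi^2,j^2\pi^2]$, and we have found all but one of them. Since $J\beta^{-4}\to\eps^2$ and $d\leq3$, dominated convergence gives $\|b^{-1}\|_2^2\to\kappa(0)$. Together with~\eqref{eq:calculus}, this shows that $\limsup_\beta\sum_{|n|>r}\|b^{-1}\iota_n\|_2^2\to0$ as $r\to\infty$. Hence, if $A\sim(A_n)$ and $A'\sim(A_n')$,
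\begin{equation}\label{eq:traces}
\Tr[b^{-1}Ab^{-1}A']\to\eps^2\sum_n(1+\pi^2|n|^2)^{-2}\lim_{\beta\to\infty}J^{-1}\Tr[A_nA_n'],
\end{equation}
whenever the limits on the right exist.

\medskip

\noindent\textbf{Step 3. Evolution of plane waves.} For a $2\pi$-periodic function $a$, let $\mathsf T[a]=(\widehat a(i-i'))_{0\leq i,i'<J}$ be its Toeplitz matrix. Suppose first that $a$ is a trigonometric polynomial of degree $r$. Outside the first and last $r$ rows, we have $\mathsf T[a]\mathsf T[a']=\mathsf T[aa']$. If $a$ is even, we also have $\sum_la(\theta_l)|e_l\rangle\langle e_l|=\mathsf T[a]$ there. A bounded function with Lipschitz constant $O(\beta)$ is uniformly close to its Fej\'er mean of degree $\lfloor\beta^2\rfloor=o(J)$. For such symbols, both identities therefore hold up to $o(\sqrt J)$ in Hilbert--Schmidt norm. By~\eqref{eq:band}, this applies to $e^{\im t\mathsf E_n}$.

The cells of the lattice have diameter $O(1/\beta)$. Hence $e^{\im k\cdot x}\sim(\mathsf D_k)$, where $\mathsf D_k$ is diagonal with entries $e^{\im k_1(x_0+i/\beta)}$. We have the exact identity
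\begin{equation}\label{eq:conj}
\mathsf T[a]\,\mathsf D_k=\mathsf D_k\,\mathsf T[a(\cdot-k_1/\beta)].
\end{equation}
By~\eqref{eq:band}, $\mathsf E_n(\theta-k_1/\beta)-\mathsf E_n(\theta)=4\pi^2n_1^2k_1\sin\theta+O(1/\beta)$. It follows that
$$ e^{\im tb}e^{\im k\cdot x}e^{-\im tb}\sim\Big(\mathsf D_k\,\mathsf T\big[e^{4\im\pi^2n_1^2k_1t\sin\theta}\big]\Big).$$
The last symbol is smooth and independent of $\beta$. By~\eqref{eq:conj}, the right side commutes with $\mathsf D_l$ up to $O(1/\beta)$. So $[\phi_l,\phi_k(t)]\sim(0)$, and~\eqref{eq:traces} gives the second limit in~\eqref{eq:lattice}.

Finally, $J^{-1}\Tr\big[\mathsf D_k\mathsf T[a]\mathsf D_l\big]=\widehat a(0)J^{-1}\Tr\mathsf D_{k+l}$. This converges to $\widehat a(0)\Id_{k_1+l_1=0}$, because $J/\beta\to\infty$. By~\eqref{eq:traces},
$$ c_b\big(e^{\im tb}e^{\im k\cdot x}e^{-\im tb},e^{\im l\cdot x}\big)\to\Id_{k_1+l_1=0}\,\kappa(k_1t).$$
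Since $\kappa$ is even and $\phi_k=\frac{1-\im}2e^{\im k\cdot x}+\frac{1+\im}2e^{-\im k\cdot x}$, the first limit in~\eqref{eq:lattice} follows.\qed

\end{document}
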